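\documentclass{article}
\usepackage[a4paper,margin=3.2cm]{geometry}
\usepackage{amsmath,amsthm,amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\renewcommand{\d}{\mathrm d}
\newcommand{\Gibbs}{\mathcal G}
\newcommand{\Stat}{\mathcal S}
\newcommand{\Cone}{\mathcal C}
\newcommand{\Pure}{\mathcal P}
\newcommand{\D}{\mathrm D}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\artanh}{artanh}
\DeclareMathOperator{\sign}{sign}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\Var}{Var}

\title{On the existence of non-Gibbsian stationary states for the homogeneous stochastic Ising model on a regular tree}
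\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider the Glauber dynamics of the ferromagnetic Ising model, with constant coupling and constant external field, on a regular tree of degree at least three. We prove that it has a stationary measure which is not Gibbs, and hence not reversible, if and only if the Gibbs measure is not unique. The earlier example of Lammers and Toninelli required space-dependent couplings and low temperature. Our proof drives the system slowly from a distant boundary, and treats separately the conditional law of a finite region and the marginal law of the surrounding spins. For large degrees we also construct time-periodic laws of any given period, in an explicit window of temperatures.
\end{abstract}

\section*{Introduction}

The stochastic Ising model on a graph is the Markov process of spins $\sigma_v=\pm1$ with generator
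\begin{equation}\label{eq:generator}
 Lf(\sigma)\,=\,\sum_v c(v,\sigma)\,\big(f(\sigma^v)-f(\sigma)\big)\,,\qquad
 c(v,\sigma)\,\equiv\,\varphi\Big(2\sigma_v\big(h+\beta\sum_{w\sim v}\sigma_w\big)\Big)\,.
\end{equation}
Here $\sigma^v$ is the configuration $\sigma$ flipped at $v$, $\beta>0$ is the inverse temperature, $h\in\R$ is the external field, and $\varphi$ is chosen so that detailed balance holds. The reversible measures are then exactly the Gibbs measures \cite[Chapter IV]{Liggett}. It is an old question whether, in infinite volume, there can be any other stationary measure. Our goal is to answer it when the graph is the regular tree $\T$ of degree $k+1\geq3$, for all values of $k,\beta,h$.

We begin with a heuristic description. Force the spins at distance $n$ from the origin $o$ to alternate between $+1$ and $-1$ with period $\tau$. For fixed $n$ and large $\tau$, the spin $\sigma_o$ follows the boundary. If a phase transition occurs, it does so with an amplitude that does not vanish for large $n$. We would like to take the limits in the opposite order, keeping $\tau$ fixed while $n\to\infty$. This would give a time-periodic law of the unforced dynamics, whose time average is stationary and cannot be reversible. The difficulty is that each generation of the tree distorts the signal slightly, and there are infinitely many generations.

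Our use of slow forcing draws on the analysis of Langevin dynamics with widely separated time scales by Alberici, Macris and Mingione \cite{AMM}. They factorise the law of the system into the conditional law of the fast variables and the marginal law of the slow ones. The first factor is compared with a Gibbs kernel through a \textit{conditional Kullback-Leibler (KL) divergence} and Pinsker's inequality. The fast variables can then be integrated out, and only an \textit{effective potential} remains. We write a similar factorisation for a finite region $W\subset\T$ with outer boundary $\partial W$:
\begin{equation}\label{eq:split}
 \nu_t(\sigma_W,\sigma_{\partial W})\,=\,\nu_t(\sigma_W|\sigma_{\partial W})\;\nu_t(\sigma_{\partial W})\,.
\end{equation}
Suppose that the first factor is close to the Gibbs kernel. Integrating out $W$ gives an effective field at the origin. We choose $W$ so that this field is a steep threshold function of averages of certain boundary spins, the \textit{inputs}. As for the second factor, we arrange that the inputs are nearly independent and that their mean is nearly a sinusoid in time. A threshold function turns a sinusoid into a square wave of fixed height. The origin can therefore serve as an input of a further copy of $W$, and the distortions do not accumulate.

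In \cite{AMM} the conditional divergence is bounded by a logarithmic Sobolev inequality, using the slowness of the conditioning variables. Here the boundary spins flip at a rate of order one, and only the forcing is slow. We use a compactness argument in place of that estimate: either the conditional divergence is small on long time scales, or a non-Gibbsian stationary measure already exists. The paper is organised as follows.

In Section \ref{sec:simple} we state the result for the heat-bath dynamics in zero field. There the threshold is $k\tanh\beta=1$.

In Section \ref{sec:general} we state it for every field and for general attractive rates (Theorem \ref{th:main}). We deduce it from an alternative (Theorem \ref{th:alternative}): in the phase transition region, either some stationary measure has conditional divergence bounded below, or there are periodic laws of all large periods.

In Section \ref{sec:example} we introduce periodically driven finite systems. We then treat an example, trees of large degree, where periodic laws can be constructed directly.

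Section \ref{sec:proof} contains the proof of Theorem \ref{th:alternative}. The conditional law, the effective field and the marginal law are studied in Subsections \ref{subsec:conditional}, \ref{subsec:circuits} and \ref{subsec:marginal} respectively. They are combined in Subsections \ref{subsec:constants} and \ref{subsec:step}. The Appendix contains the graphical construction and a covariance estimate.

\subsection*{Motivations and earlier results}

Detailed balance describes a system in contact with a single heat bath. One expects such a system to have no steady states other than the equilibrium ones. Holley \cite{Holley} proved this on $\Z^d$ for translation invariant measures, using the free energy as a Lyapunov function. Holley and Stroock \cite{HS} removed the invariance assumption for $d\leq2$, and in these dimensions Jahnel and K\"oppl \cite{JK} also excluded time-periodic laws. Beyond these cases the question is raised in Problem IV.7.1 of Liggett's book \cite{Liggett}; see also \cite{EFS}. Shriver \cite{Shriver} extended Holley's theorem to shift-invariant measures on a class of groups that contains the free groups. Thus non-amenability alone does not produce invariant counterexamples.

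The closest earlier work is due to Lammers and Toninelli \cite{LT}. They asked whether there are graphs on which the stochastic Ising model has a non-reversible stationary measure. They constructed one on a regular tree at low temperature, for a space-dependent choice of couplings that singles out a direction in the tree. This leaves open the usual model, in which all the edges and all the vertices are equivalent. We settle that case on the whole phase diagram. To our knowledge it is the first example with constant couplings on a transitive graph. We make no claim about the nearest-neighbour model on $\Z^d$, $d\geq3$.

Besides \cite{AMM}, we borrow the following ideas. Restoring a noisy signal by redundancy and thresholding goes back to von Neumann \cite{vN}. Realising any intermediate effective field by plus and minus subtrees is the construction of Bleher and Ganikhodjaev \cite{BG}. Our covariance estimate is a variant of the decay of correlations for factors of i.i.d.\ processes on trees \cite{BSV}, and we prove it with the variance weights of \cite{Owen}.

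\section{Definitions and main result in zero field}\label{sec:simple}

Fix $k\geq2$ and a vertex $o\in\T$. For finite $W\subset\T$ let $\partial W$ be the set of vertices outside $W$ with a neighbour in $W$. We denote by $\mu_W(\,\cdot\,|\sigma)$ the Gibbs distribution on $\{\pm1\}^W$ with boundary condition $\sigma_{\partial W}$. Its weights are proportional to
\begin{equation}
 \exp\Big(\beta\sum_{\{v,w\}:\ v\sim w,\ \{v,w\}\cap W\neq\emptyset}\sigma_v\sigma_w\,+\,h\sum_{v\in W}\sigma_v\Big)\,.
\end{equation}
Let $\Gibbs$ be the set of \textit{Gibbs measures}, that is, of probability measures on $\{\pm1\}^{\T}$ with these conditional distributions. Throughout the paper ``non-Gibbsian'' means not in $\Gibbs$. Let $(P_t)_{t\geq0}$ be the Feller semigroup generated by \eqref{eq:generator}, and let $\Stat$ be the set of its \textit{stationary} probability measures. Gibbs measures are reversible, so $\Gibbs\subseteq\Stat$.

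The \textit{heat-bath dynamics} corresponds to $\varphi(s)=(1+e^s)^{-1}$.

\begin{theorem}[Main result in zero field]\label{th:simple}
Consider the heat-bath dynamics on $\T$ with $h=0$.
\begin{itemize}
\item[i)] If $k\tanh\beta\leq1$, the Gibbs measure is the only stationary measure.
\item[ii)] If $k\tanh\beta>1$, there exists a stationary measure which is not a Gibbs measure.
\end{itemize}
\end{theorem}

\begin{remark}
The measure in part ii) is not reversible, although the rates satisfy detailed balance, are bounded away from zero, and are invariant under all the automorphisms of $\T$.
\end{remark}

\section{General fields and rates, and the conditional KL divergence}\label{sec:general}

From now on $h\in\R$ is arbitrary, and $\varphi:\R\to(0,\infty)$ is any function such that
\begin{itemize}
\item[(R1)] $\varphi(s)=e^{-s}\varphi(-s)$ for all $s$ (detailed balance);
\item[(R2)] $\varphi$ is non-increasing (attractiveness).
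\end{itemize}
Both the heat-bath and the Metropolis dynamics are included.

\begin{theorem}[Main result]\label{th:main}
Let $k\geq2$, $\beta>0$, $h\in\R$, and assume \textup{(R1), (R2)}. Then $\Stat=\Gibbs$ if and only if $\Gibbs$ has a single element.
\end{theorem}

Let us recall the phase diagram \cite[Chapter 12]{Georgii}. Integrating out a spin subject to a field $x$ produces on its neighbour the \textit{effective field}
\begin{equation}
 F(x)\,\equiv\,\artanh(\theta\tanh x)\,,\qquad \theta\equiv\tanh\beta\,,\qquad F(\pm\infty)=\pm\beta\,.
\end{equation}
The derivative $F'$ is even, strictly decreasing in $|x|$, and satisfies $0<F'\leq\theta$. Set $\Phi(x)\equiv h+kF(x)$ and let $x_-\leq x_+$ be the smallest and the largest fixed point of $\Phi$. The iterates $\Phi^n(+\infty)$ decrease to $x_+$, and $\Phi^n(-\infty)$ increase to $x_-$. The Gibbs measure is unique if and only if $x_-=x_+$. For $h=0$ this means $k\theta\leq1$, so Theorem \ref{th:simple} is a special case of Theorem \ref{th:main}.

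Following \cite{AMM}, we measure the distance of the first factor in \eqref{eq:split} from equilibrium by
\begin{equation}
 \D_W(\nu)\,\equiv\,\sum_{\sigma_W,\,\sigma_{\partial W}}\nu(\sigma_W,\sigma_{\partial W})\,\log\frac{\nu(\sigma_W|\sigma_{\partial W})}{\mu_W(\sigma_W|\sigma)}\;.
\end{equation}
This is a weakly continuous function of $\nu$, and it vanishes on $\Gibbs$.

For a $\tau$-periodic function $m$ we write
\begin{equation}
 \omega\equiv\frac{2\pi}{\tau}\,,\qquad \langle m\rangle\equiv\frac1\tau\int_0^\tau m(t)\,\d t\,,\qquad \widehat m\equiv\frac1\tau\int_0^\tau m(t)\,e^{-\mathrm i\omega t}\,\d t\,.
\end{equation}

\begin{definition}
A probability measure $\nu$ is an \textit{oscillating law of period $\tau$} if $\nu P_\tau=\nu$ and the magnetisation $m(t)\equiv\nu P_t(\sigma_o)$ satisfies $\widehat m\neq0$.
\end{definition}

\begin{theorem}\label{th:alternative}
Suppose $x_-<x_+$. There exist a finite set $W_*\subset\T$ and $\delta>0$, depending only on $k,\beta,h$, such that for every $\varphi$ satisfying \textup{(R1), (R2)} at least one of the following holds:
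\begin{itemize}
\item[i)] there exists $\nu\in\Stat$ with $\D_{W_*}(\nu)\geq\delta\,$;
\item[ii)] for every sufficiently large $\tau$ there exists an oscillating law of period $\tau$.
\end{itemize}
\end{theorem}

We prove Theorem \ref{th:alternative} in Section \ref{sec:proof}. To deduce the main result from it we need one lemma.

\begin{lemma}\label{lem:average}
If $\nu$ is an oscillating law of period $\tau$, then $\bar\nu\equiv\tau^{-1}\int_0^\tau\nu P_t\,\d t$ belongs to $\Stat\setminus\Gibbs$.
\end{lemma}

\begin{proof}
Periodicity gives $\bar\nu\in\Stat$. The complex measure $\widehat\nu\equiv\tau^{-1}\int_0^\tau e^{-\mathrm i\omega t}\,\nu P_t\,\d t$ satisfies $|\widehat\nu|\leq\bar\nu$, so $\widehat\nu=f\bar\nu$ with $|f|\leq1$. We have $f\neq0$ because $\widehat\nu(\sigma_o)=\widehat m\neq0$. Moreover $\widehat\nu P_s=e^{\mathrm i\omega s}\,\widehat\nu$ for $s\geq0$. If $\bar\nu$ were Gibbs, $P_s$ would be self-adjoint on $L^2(\bar\nu)$, and the last identity would read $P_sf=e^{\mathrm i\omega s}f$. For $s=\tau/4$ this gives a non-real eigenvalue, which is impossible.
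\end{proof}

\begin{proof}[Proof that Theorem \ref{th:main} follows from Theorem \ref{th:alternative}]
If the Gibbs measure is not unique, then $x_-<x_+$. Case i) gives an element of $\Stat\setminus\Gibbs$ directly, and case ii) gives one by Lemma \ref{lem:average}.

The converse is classical. By attractiveness, the restriction of any $\nu\in\Stat$ to a finite set $W$ lies stochastically between $\mu_W(\,\cdot\,|-)$ and $\mu_W(\,\cdot\,|+)$. If the Gibbs measure is unique, both bounds converge to it as $W\uparrow\T$.
\end{proof}

\begin{remark}
The proof does not tell which case of Theorem \ref{th:alternative} occurs, so it does not give a formula for the stationary measure. We expect oscillating laws to exist whenever $x_-<x_+$, but we prove this only in the range of Theorem \ref{th:example}.
\end{remark}

\section{Driven systems and an example}\label{sec:example}

\subsection{Periodically driven finite systems}

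Fix $\tau>0$. A \textit{driven system} consists of a finite set $\Lambda\subset\T$ and, for each $w\in\partial\Lambda$, a piecewise constant $\tau$-periodic \textit{signal} $b_w:\R\to\{\pm1\}$. The spins in $\Lambda$ evolve with the rates \eqref{eq:generator}, while $\sigma_w(t)=b_w(t)$ on $\partial\Lambda$. The remaining spins are irrelevant and are set equal to $+1$.

All driven systems are realised on one probability space, by means of i.i.d.\ Poisson processes $(Z_v)_{v\in\T}$ which we call the \textit{noise}. Signals may be random, in which case they are independent of the noise and $\E$ averages over both. The following standard facts are proved in Subsection \ref{subsec:graphical}.

\begin{lemma}\label{lem:driven}
Every driven system defines a process $(\sigma(t))_{t\in\R}$ with $\tau$-periodic law. It is a function of the signals and of $(Z_v)_{v\in\Lambda}$, covariant under time shifts and tree automorphisms. Moreover:
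\begin{itemize}
\item[a)] Consider two systems on $\Lambda,\Lambda'$ and let $A\subseteq\Lambda\cap\Lambda'$. If $\sigma\leq\sigma'$ on $\partial A$ at all times, then $\sigma\leq\sigma'$ on $A$ at all times.
\item[b)] If the signals equal a constant $b$ during $[t-s,t]$, the total variation distance between the law of $\sigma_\Lambda(t)$ and $\mu_\Lambda(\,\cdot\,|b)$ is at most $Ce^{-cs}$, with $C,c>0$ independent of $\tau$.
\item[c)] Take a sequence of systems of period $\tau$ whose sets $\Lambda_n$ contain balls around $o$ of diverging radius. If $m_n(t)\equiv\E\sigma_o(t)$ satisfies $\inf_n|\widehat m_n|>0$, there exists an oscillating law of period $\tau$.
\end{itemize}
\end{lemma}

Removing an edge splits $\T$ into two rooted $k$-ary trees. A \textit{cone of depth $n$} is a finite subtree of the rooted $k$-ary tree, containing at least all vertices at distance less than $n$ from the root, together with signals on its outer boundary in that tree. We obtain a driven system by joining the roots of two cones with an edge. We also obtain one by freezing the spin at the parent of the root of a single cone. The \textit{pure cones} $\Pure_n^\pm$ have the constant signal $\pm1$ at all vertices at distance $n$ from the root.

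A \textit{delayed copy} of a random cone is an independent copy in which every signal $b_w(\cdot)$ is replaced by $b_w(\cdot+S)$. The shift $S$ is the same for all $w$, is independent of everything else, and has density $(1+\cos\omega s)/\tau$ on $[0,\tau)$. This choice removes all the higher harmonics, since for any real $\tau$-periodic function $m$
\begin{equation}\label{eq:filter}
 \E\,m(t+S)\,=\,\langle m\rangle+|\widehat m|\cos(\omega t+\vartheta)\,,\qquad \vartheta\equiv\arg\widehat m\,.
\end{equation}

\subsection{Trees of large degree: periodic laws of every period}

When $k$ is large, a single vertex already acts as a threshold function. This gives a short illustration of the method. It is not needed in Section \ref{sec:proof}.

\begin{theorem}\label{th:example}
Let $\tau>0$ and $K\equiv3000\sqrt{1+\omega^2}$. If $h=0$ and $K/k\leq\beta\leq1/(4\sqrt k)$, the heat-bath dynamics has an oscillating law of period $\tau$.
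\end{theorem}

\begin{proof}
Set $\gamma_0\equiv1/(3\sqrt{1+\omega^2})$. The hypotheses give $\beta k\gamma_0\geq1000$ and $\gamma_0\sqrt k\geq4000$. In any driven system, for $v\in\Lambda$,
\begin{equation}\label{eq:mean}
 \frac{\d}{\d t}\E\sigma_v\,=\,-\E\sigma_v+\E\tanh\Big(\beta\sum_{w\sim v}\sigma_w\Big)\,.
\end{equation}
Given a cone with root $o$, let $\sigma^-\leq\sigma^+$ be the processes with the parent of $o$ frozen at $-1$ and $+1$. Put $e_v\equiv\sup_t\E(\sigma^+_v-\sigma^-_v)$. By \eqref{eq:mean}, $e_v\leq\beta\sum_{w\sim v}e_w$ for $v\in\Lambda$. Here $e_w=2$ at the parent of $o$, and $e_w=0$ on the rest of $\partial\Lambda$. The adjacency operator of $\T$ has norm $2\sqrt k$, hence $\|e\|_{\ell^2(\Lambda)}\leq\frac12\|e\|_{\ell^2(\Lambda)}+2\beta$. Therefore
\begin{equation}\label{eq:weak}
 \E\big(\sigma^+_o(t)-\sigma^-_o(t)\big)\,\leq\,4\beta\,.
\end{equation}

Let $\Cone_1$ be a single vertex whose children carry the signal $\sign\cos\omega t$. Let $\Cone_{n+1}$ be a vertex whose children are the roots of $k$ delayed copies of $\Cone_n$. Write $m_n(t)\equiv\E\sigma_o^+(t)$ for the cone $\Cone_n$. All signals change sign after half a period, so spin-flip symmetry gives $\langle\E\sigma_o^+\rangle=-\langle\E\sigma_o^-\rangle$. Thus $|\langle m_n\rangle|\leq2\beta$ by \eqref{eq:weak}.

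We claim that $|\widehat m_n|\geq\gamma_0$ for all $n$. Assume this for $n$ and consider the process $\sigma^+$ in $\Cone_{n+1}$. Compare each child of $o$ with the spin it would have if $o$ were frozen at $+1$. The latter spins are independent, with mean given by \eqref{eq:filter}. By Lemma \ref{lem:driven}a) and \eqref{eq:weak},
\begin{equation}
 \E\,\Big|\frac1k\sum_{w\sim o}\sigma^+_w(t)-|\widehat m_n|\,p(t)\Big|\,\leq\,4\beta+2\beta+\frac1{\sqrt k}+\frac1k\,\leq\,\frac4{\sqrt k}\,,
\end{equation}
where $p(t)\equiv\cos(\omega t+\arg\widehat m_n)$. Let $u(t)\equiv\E\tanh(\beta\sum_{w\sim o}\sigma^+_w(t))$. When $|p(t)|\geq1/10$, Markov's inequality gives
\begin{equation}
 u(t)\,\sign p(t)\,\geq\,\tanh\Big(\frac{\beta k\gamma_0}{20}\Big)-\frac{160}{\gamma_0\sqrt k}\,\geq\,0.9\,.
\end{equation}
Hence $u\,p\geq0.9\,|p|-0.19$ at all times. Since $\langle|p|\rangle=2/\pi$, we get $|\widehat u|\geq1/3$. Equation \eqref{eq:mean} gives $(1+\mathrm i\omega)\,\widehat m_{n+1}=\widehat u$, which proves the claim for $n+1$. For $\Cone_1$ we have $u(t)\sign\cos\omega t\geq\tanh(\beta(k-1))\geq0.9$, and the same computation applies.

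Finally join $\Cone_n$ to $\Pure_n^+$. By \eqref{eq:weak}, the first harmonic at $o$ has modulus at least $\gamma_0-4\beta>0$. We conclude by Lemma \ref{lem:driven}c).
\end{proof}

\section{Proof of Theorem \ref{th:alternative}}\label{sec:proof}

Throughout this section $x_-<x_+$. Assuming that case i) fails, we construct cones of arbitrary depth and fixed period whose root oscillates with an amplitude bounded below. Two features of the example have to be replaced. The single vertex of large degree becomes a large finite region. The weak coupling bound \eqref{eq:weak} becomes a pigeonhole argument, valid at every temperature.

\subsection{The conditional law on long time scales}\label{subsec:conditional}

\begin{proposition}\label{prop:conditional}
Let $W_*$ be finite, let $\eps>0$, and suppose that $\D_{W_*}(\nu)<\eps^2/8$ for all $\nu\in\Stat$. Then there is an integer $n_1$, independent of $\tau$, with the following property. Consider a driven system such that $\Lambda$ contains the ball of radius $n_1$ around $o$. For $o\in W\subseteq W_*$ set
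\begin{equation}\label{eq:mu}
 m(t)\equiv\E\,\sigma_o(t)\,,\qquad u(t)\equiv\E\,\mu_W\big(\sigma_o\,|\,\sigma(t)\big)\,.
\end{equation}
Then $|\widehat m-\widehat u|\leq\eps+2\omega n_1$.
\end{proposition}

\begin{proof}
Let $\nu_{t,n}$ be the law of $\sigma(s)$ averaged over $s\in[t,t+n]$. We claim that there is $n$ such that $\D_{W_*}(\nu_{t,n})\leq\eps^2/8$ for every $t$ and every driven system, of any period, containing the ball of radius $n$.

Otherwise choose a counterexample $\nu^{(n)}$ for each $n$. For a local function $f$ and large $n$, Dynkin's formula gives $|\nu^{(n)}(Lf)|\leq2\|f\|_\infty/n$. Local functions form a core for $L$, so every weak limit point $\nu$ is stationary \cite[Chapter I]{Liggett}. By continuity $\D_{W_*}(\nu)\geq\eps^2/8$, against the hypothesis. Let $n_1$ be the integer given by the claim.

The function $G(\sigma)\equiv\sigma_o-\mu_W(\sigma_o|\sigma)$ depends only on the spins in $W_*\cup\partial W_*$. It satisfies $|G|\leq2$ and $\mu_{W_*}(G|\sigma)=0$. By Pinsker's inequality,
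\begin{equation}
 \Big|\frac1{n_1}\int_0^{n_1}(m-u)(t+s)\,\d s\Big|\,=\,|\nu_{t,n_1}(G)|\,\leq\,2\sqrt{2\,\D_{W_*}(\nu_{t,n_1})}\,\leq\,\eps\,.
\end{equation}
A time shift by $s$ multiplies the first harmonic by $e^{\mathrm i\omega s}$. Hence the first harmonic of this moving average differs from $\widehat m-\widehat u$ by at most $2\omega n_1$.
\end{proof}

\subsection{Effective fields: construction of a threshold function}\label{subsec:circuits}

A \textit{circuit} is a finite rooted tree in which every vertex has either $k$ children or none. Each leaf is either an \textit{input} or carries a \textit{constant} in $[x_-,x_+]$. Given values in $[-\infty,\infty]$ at the inputs, the \textit{output} is the value at the root of the recursion
\begin{equation}\label{eq:recursion}
 x_v\,=\,h+\sum_{w\text{ child of }v}F(x_w)\,=\,\frac1k\sum_{w\text{ child of }v}\Phi(x_w)\,.
\end{equation}
This is the field at the root once all the other spins are integrated out. A leaf with value $\pm\infty$ represents a spin conditioned to be $\pm1$. The output is strictly increasing and $1$-Lipschitz in the value of each leaf. A circuit is \textit{pure} if all its constants belong to $\{x_-,x_+\}$.

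\begin{lemma}\label{lem:pure}
Every circuit can be made pure, with an arbitrarily small uniform change of its output, by replacing its constant leaves with pure circuits without inputs.
\end{lemma}

\begin{proof}
The images of $[x_-,x_+]$ under the maps
\[
 x'\mapsto h+iF(x_+)+(k-1-i)F(x_-)+F(x')\,,\qquad i=0,\dots,k-1\,,
\]
cover $[x_-,x_+]$. So any constant can be replaced by a vertex with $k-1$ pure leaves and one new constant. Repeat this $n$ times and replace the last constant by $x_-$. The error is at most $\theta^n(x_+-x_-)$.
\end{proof}

The phase transition provides a circuit that amplifies small perturbations.

\begin{lemma}\label{lem:gate}
There exist $x_0\in(x_-,x_+)$, $g>1$, and a circuit with $\kappa\geq2$ inputs whose output $\Gamma$ satisfies
\begin{equation}
 \Gamma(x_0,\dots,x_0)=x_0\,,\qquad \partial_i\Gamma(x_0,\dots,x_0)=g/\kappa\quad\text{for }i=1,\dots,\kappa\,.
\end{equation}
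Moreover, set $\chi(x)\equiv x_0+F(x)-F(x_0)$. For every sufficiently small $|b|$, the map $\chi+b$ is the output of a circuit of depth one with one input.
\end{lemma}

\begin{proof}
Use the coordinate $z=(x-x_-)/(x_+-x_-)$. Then $\Phi$ becomes an increasing map $f$ with $f(0)=0$ and $f(1)=1$. By \eqref{eq:recursion}, a vertex with one input and $k-1$ constants can realise $z\mapsto f(z)/k+c$ for any $c\in[0,1-1/k]$. Thus the last assertion holds as soon as the point $z_0$ corresponding to $x_0$ satisfies
\begin{equation}\label{eq:interior}
 0\,<\,z_0-f(z_0)/k\,<\,1-1/k\,.
\end{equation}

Suppose first that $\Phi$ has a fixed point $x_0\in(x_-,x_+)$. By Rolle's theorem, $\Phi'=1$ at a point on each side of $x_0$. Since $\Phi'$ is even and strictly decreasing in $|x|$, we get $g\equiv\Phi'(x_0)>1$. A single vertex with $k$ inputs is the required circuit, and \eqref{eq:interior} follows from $f(z_0)=z_0$.

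Otherwise, up to a global spin flip, $f(z)>z$ on $(0,1)$. We also have $f(z)>z$ for $z<0$, because $f$ is bounded and $0$ is its smallest fixed point. Hence $f'(0)=1$. Choose $n\geq2$ with $f^n(\frac1{2k})>\frac12$, and set $J(z)\equiv f^n(z)/k-z$. Then $J(0)=0$, $J'(0)<0$ and $J(\frac1{2k})>0$. Before the first positive zero of $J$ there is therefore a point $z_0\in(0,\frac1{2k})$ with $J(z_0)<0<J'(z_0)$.

Take a root with $k-1$ constant children and one child carrying a complete tree of depth $n-1$, all of whose leaves are inputs. Choose the constants so that $c=-J(z_0)\in(0,\frac1{2k})$. When all the inputs equal $z$, the output is $f^n(z)/k+c$. This map fixes $z_0$ with derivative $g\equiv1+J'(z_0)>1$. The partial derivatives are equal by symmetry. Finally, $f(z_0)\leq f^n(z_0)$ gives $0<-J(z_0)\leq z_0-f(z_0)/k<\frac1{2k}$, which proves \eqref{eq:interior}.
\end{proof}

Set $\psi(x)\equiv\Gamma(x,\dots,x)$. We fix $\rho>0$ such that
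\begin{equation}\label{eq:rho}
 [x_0-\rho,x_0+\rho]\subset(x_-,x_+)\qquad\text{and}\qquad \psi'\geq\frac{1+g}2\ \text{ on this interval.}
\end{equation}
A circuit is called \textit{$\ell$-separated} if every input has an ancestor at distance $\ell$ with no other input among its descendants.

\begin{proposition}[Threshold circuits]\label{prop:threshold}
For every $\eps\in(0,1)$ there is an integer $B=B(\eps)$ with the following property. Let $a_-<a_+$ be real numbers, let $q\in[-1,1]$, and let $\ell,N$ be positive integers. There exists an $\ell$-separated circuit whose inputs are divided into $B$ blocks, each of size at least $N$, such that, when each input $i$ has value $a_{\xi_i}$ with $\xi_i=\pm1$:
\begin{itemize}
\item[i)] if the average of $\xi$ over every block is at least $q+\eps$, the output is at least $x_0+\rho\,$;
\item[ii)] if the average of $\xi$ over every block is at most $q-\eps$, the output is at most $x_0-\rho\,$.
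\end{itemize}
\end{proposition}

It will be essential that $B$ does not depend on $a_\pm,\ell,N$.

\begin{proof}
The circuit has three layers, which we describe starting from the inputs.

\textit{Centring.} The map $\chi$ is a strictly increasing contraction with fixed point $x_0$. Set
\begin{equation}
 \lambda\equiv\frac{\chi^n(a_+)-\chi^n(a_-)}2>0\,,\qquad b\equiv x_0-\lambda q-\frac{\chi^n(a_+)+\chi^n(a_-)}2\,.
\end{equation}
Both tend to $0$ as $n\to\infty$. For large $n\geq\ell$, Lemma \ref{lem:gate} lets us pass each input through its own circuit $(\chi+b)\circ\chi^{n-1}$. This ensures $\ell$-separation and sends $a_\xi$ to $x_0+\lambda(\xi-q)$.

\textit{Averaging.} The second derivatives of $\Gamma$ are bounded. Hence, for some $C>0$,
\begin{equation}
 \Big|\Gamma(x_0+y_1,\dots,x_0+y_\kappa)-x_0-\frac g\kappa\sum_iy_i\Big|\,\leq\,C\max_i y_i^2\,.
\end{equation}
Set $C_1\equiv9C/(g^2-g)$ and $\alpha\equiv\eps/(2C_1)$. Let $M$ be the largest integer with $g^M\lambda\leq\alpha$. We take $n$ so large that $\kappa^M\geq N$. A block consists of $\kappa^M$ centred inputs, combined through $M$ generations of copies of $\Gamma$.

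We claim that a value $x$ obtained after $s\leq M$ generations satisfies
\begin{equation}\label{eq:linear}
 \big|x-x_0-g^s\lambda\,(\bar\xi-q)\big|\,\leq\,C_1\,(g^s\lambda)^2\,,
\end{equation}
where $\bar\xi$ is the average of the inputs below it. This is trivial for $s=0$. If it holds for $s$, then $|x-x_0|\leq3g^s\lambda$, because $|\bar\xi-q|\leq2$ and $C_1\alpha\leq1$. The error after $s+1$ generations is then at most $(gC_1+9C)(g^s\lambda)^2=C_1(g^{s+1}\lambda)^2$, which proves the claim.

Since $\alpha/g<g^M\lambda\leq\alpha$, a block with $\bar\xi\geq q+\eps$ has output at least $x_0+\alpha\eps/(2g)$. A block with $\bar\xi\leq q-\eps$ has output at most $x_0-\alpha\eps/(2g)$.

\textit{Saturation.} By \eqref{eq:rho} and the monotonicity of $\psi$, there is $M'$, independent of $a_\pm,q,\ell,N$, such that
\[
 \psi^{M'}\Big(x_0+\frac{\alpha\eps}{2g}\Big)\geq x_0+\rho\,,\qquad \psi^{M'}\Big(x_0-\frac{\alpha\eps}{2g}\Big)\leq x_0-\rho\,.
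\]
Combine $B\equiv\kappa^{M'}$ blocks through $M'$ further generations of $\Gamma$. Both assertions follow by monotonicity.
\end{proof}

\subsection{The marginal law of the boundary spins}\label{subsec:marginal}

We turn pure circuits into cones as follows. To \textit{complete a pure circuit at depth $n$}, attach a cone $\Pure_n^\pm$ at each leaf with constant $x_\pm$, and a prescribed cone at each input. In each case the leaf becomes the root of the attached cone. We first check that a pure cone supplies the intended constant, whatever happens outside it.

\begin{lemma}\label{lem:cones}
There is a sequence $\eta_d\to0$, depending only on $k,\beta,h$, with the following property. Suppose that a driven system contains a cone $\Pure_n^\pm$, and let $1\leq d<n$. Let $X_d(t)$ be the value of \eqref{eq:recursion} at its root when the vertices $w$ at depth $d$ in the cone have values $\sigma_w(t)\cdot\infty$. Then $\E|X_d(t)-x_\pm|\leq\eta_d$ for all $t$.
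\end{lemma}

\begin{proof}
We treat the plus case; the other is symmetric. Put $z_d\equiv\Phi^d(+\infty)$, so that $X_d\leq z_d$ and $z_d\downarrow x_+$. By Lemma \ref{lem:driven}a), b), the configuration in the cone dominates the Gibbs distribution $\mu$ with $+1$ at depth $n$ and $-1$ at the parent of the root. Since $X_d$ is increasing in the spins,
\begin{equation}
 \E\tanh(X_d(t)-\beta)\,\geq\,\mu\big(\tanh(X_d-\beta)\big)\,=\,\tanh(z_n-\beta)\,\geq\,\tanh(x_+-\beta)\,.
\end{equation}
The equality holds because both of its sides are the $\mu$-mean of the root spin. So the non-negative variable $\tanh(z_d-\beta)-\tanh(X_d(t)-\beta)$ has mean at most $z_d-x_+$. Both $X_d$ and $z_d$ lie in $[h-k\beta,h+k\beta]$. It follows that $\E(z_d-X_d(t))\leq C(z_d-x_+)$ with $C=C(k,\beta,h)$.
\end{proof}

We now come to the inputs. An oscillating cone attached to a larger system feels the reaction of that system. We need to bound this effect uniformly in the depth and in the period. To do so we offer the cone $N$ possible points of attachment, and select one to which it is insensitive.

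Fix $r\geq1$ and $N\equiv k^r$. For $0\leq j\leq N$, the \textit{hub} $H_j$ is the complete circuit of depth $r$ whose first $j$ leaves carry $x_+$ and whose other leaves carry $x_-$. We call $y_j$ its output.

Let $\Cone$ be a random cone of depth $n$ with root $o$. Its \textit{$j$-th test system at depth $n$} is obtained by joining $o$ to the root of $H_j$, completed at depth $n$. We write $m_j(t)\equiv\E\sigma_o(t)$ in this system. By Lemma \ref{lem:driven}a), $-1\leq m_0\leq\dots\leq m_N\leq1$. Hence there is $j\in\{1,\dots,N\}$ such that
\begin{equation}\label{eq:pigeon}
 \langle m_j-m_{j-1}\rangle\,\leq\,\frac2N\,.
\end{equation}

The \textit{relay} $R_j$ is the following pure circuit. Join a vertex $o$ to the root of $H_j$, delete the $j$-th leaf of $H_j$, and take the former parent of that leaf as the new root. The only input of $R_j$ is $o$. Let $R_j[\Cone]$ be the completion of $R_j$ at depth $n$, with $\Cone$ at the input. By construction, joining $R_j[\Cone]$ to $\Pure_n^+$ gives the $j$-th test system, and joining it to $\Pure_n^-$ gives the $(j-1)$-th.

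\begin{proposition}\label{prop:marginal}
Let $j$ satisfy \eqref{eq:pigeon}. Complete a $2r$-separated pure circuit at depth $n$, with independent delayed copies of $R_j[\Cone]$ at its inputs. Join the result to any deterministic cone of depth $n$. Let $o_i$ be the root of the copy of $\Cone$ belonging to input $i$. Then for every set $I$ of at least $N$ inputs, every $t$ and every $\eps\in(0,1)$,
\begin{equation}\label{eq:LLN}
 \P\Big(\,\Big|\frac1{|I|}\sum_{i\in I}\sigma_{o_i}(t)-\langle m_j\rangle-|\widehat m_j|\cos(\omega t+\vartheta)\Big|>2\eps\Big)\,\leq\,\frac7{N\eps^2}\,,
\end{equation}
where $\vartheta\equiv\arg\widehat m_j$.
\end{proposition}

\begin{proof}
Let $p_i$ be the parent of input $i$ in the circuit. Remove the edge between them, and let $\T_i$ be the half of $\T$ containing $p_i$, rooted at $p_i$. Consider the two auxiliary systems made of the $i$-th copy of $R_j[\Cone]$ and of a cone $\Pure_n^\pm$ placed on $\T_i$. We run them with the same noise as the true system, and call $\xi_i^\pm$ their spins at $o_i$ at time $t$.

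Every signal of the true system lies at depth at least $n$ in an attached cone that does not contain $p_i$. So all the vertices of $\T_i$ at distance less than $n$ from $p_i$ belong to $\Lambda$. Lemma \ref{lem:driven}a) then gives
\begin{equation}
 \xi_i^-\,\leq\,\sigma_{o_i}(t)\,\leq\,\xi_i^+\,.
\end{equation}
The auxiliary systems are delayed copies of the test systems $j-1$ and $j$. The density of the delay is at most $2/\tau$. By \eqref{eq:filter} and \eqref{eq:pigeon} we obtain
\begin{equation}\label{eq:aux}
 \E\xi_i^+=\langle m_j\rangle+|\widehat m_j|\cos(\omega t+\vartheta)\,,\qquad \E\,|\xi_i^+-\sigma_{o_i}(t)|\leq\frac4N\,.
\end{equation}

The variables $\xi_i^+$ are not independent, because the auxiliary systems overlap. We bound their covariances by symmetry. Let $A_i$ consist of the ancestor of input $i$ at distance $2r$ and all its descendants. By separation, the sets $A_i$ are disjoint. The complement of $A_i$ is one of the $k^{2r}=N^2$ subtrees of $\T_i$ rooted at distance $2r$ from $p_i$.

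Condition on all the signals. Then $\xi_i^+$ is a function of the noise at finitely many vertices. It is invariant under the automorphisms of $\T$ that fix every vertex outside $\T_i$, and these permute the $N^2$ subtrees transitively. Lemma \ref{lem:cov} shows that the conditional covariance of $\xi_i^+$ and $\xi_{i'}^+$ is at most $2/N$ for $i\neq i'$. The conditional mean of $\xi_i^+$ depends only on the signals of the $i$-th copy, so the conditional means are independent. Therefore
\begin{equation}
 \Var\Big(\frac1{|I|}\sum_{i\in I}\xi_i^+\Big)\,\leq\,\frac1{|I|}+\frac2N\,\leq\,\frac3N\,.
\end{equation}
By \eqref{eq:aux} and the inequalities of Chebyshev and Markov, the probability in \eqref{eq:LLN} is at most $3/(N\eps^2)+4/(N\eps)$.
\end{proof}

\subsection{Choice of the constants: proof of Theorem \ref{th:alternative}, first part}\label{subsec:constants}

The constants are chosen in the following order.
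\begin{enumerate}
\item With $x_0,\rho$ as in \eqref{eq:rho}, set
\begin{equation}\label{eq:gamma}
 \gamma\equiv\frac14\min_{|z|\leq\beta}\big(\tanh(x_0+\rho+z)-\tanh(x_0-\rho+z)\big)\in\big(0,\tfrac12\big)\,,\qquad \eps\equiv\frac{\gamma^2}{100}\,.
\end{equation}
\item Take $B=B(\eps)$ from Proposition \ref{prop:threshold}. Then take $r$ such that $N=k^r\geq7B/\eps^3$.
\item For $1\leq j\leq N$, let $a_-^j<a_+^j$ be the outputs of the relay $R_j$ when its input is $-\infty$ and $+\infty$. For each $q\in\eps\Z\cap[-1,1]$, let $Q_{j,q}$ be the circuit given by Proposition \ref{prop:threshold} for $a_\pm^j$, $q$, $\ell=2r$ and $N$. By Lemma \ref{lem:pure}, choose a pure version $Q'_{j,q}$ whose output differs by at most $\eps$. There are finitely many pairs $(j,q)$.
\item Form a finite subtree of $\T$ by placing $Q'_{j,q}$ with its root at $o$, attaching $R_j$ at each of its inputs, and joining a hub to $o$. The shape of a hub does not depend on its index. Let $N_{j,q}$ be the number of constant leaves of this tree. Choose $d$ such that $N_{j,q}\,\eta_d\leq\eps$ for all $(j,q)$.
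\item Extend that tree by $d$ complete generations below each constant leaf, and let $W_{j,q}$ be the set of its non-leaf vertices. Thus $\partial W_{j,q}$ consists of the inputs of the relays and of the vertices at depth $d$ below the constant leaves. Let $W_*$ be a ball containing all the sets $W_{j,q}$, and let $\delta\equiv\eps^2/8$.
\end{enumerate}
All these objects depend only on $k,\beta,h$.

Suppose that case i) of Theorem \ref{th:alternative} fails for this choice of $W_*$ and $\delta$. Take $n_1$ from Proposition \ref{prop:conditional}, and fix $n_0>\max(n_1,d)$. We will show that, for every sufficiently large $\tau$, the following statement holds for all $n\geq n_0$:
\begin{itemize}
\item[$(\mathrm I_n)$] there is a random cone $\Cone_n$, of depth $n$ and period $\tau$, whose test systems at depth $n$ satisfy $|\widehat m_j|\geq\gamma$ for all $j=0,\dots,N$.
\end{itemize}
Case ii) then follows from Lemma \ref{lem:driven}c).

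Let $\Cone_{n_0}$ have the signal $\sign\cos\omega t$ at all vertices at distance $n_0$ from its root. Apply Lemma \ref{lem:driven}b) to each of its finitely many test systems. As $\tau\to\infty$, the function $s\mapsto m_j(s\tau)$ converges almost everywhere to a square wave with values $\tanh(\Phi^{n_0}(\pm\infty)+z)$, for some $|z|\leq\beta$ depending on $j$. By \eqref{eq:rho} and \eqref{eq:gamma} these values differ by at least $4\gamma$. Hence $\liminf_{\tau\to\infty}|\widehat m_j|\geq4\gamma/\pi>\gamma$.

From now on $\tau$ is any period large enough that $(\mathrm I_{n_0})$ holds and $2\omega n_1\leq\eps$.

\subsection{Regeneration of the signal: proof of Theorem \ref{th:alternative}, second part}\label{subsec:step}

Assume $(\mathrm I_n)$ and let $m_0,\dots,m_N$ be the magnetisations of the test systems of $\Cone_n$. Choose $j$ as in \eqref{eq:pigeon}, and choose $q\in\eps\Z\cap[-1,1]$ with $|q-\langle m_j\rangle|\leq\eps$. We define $\Cone_{n+1}$ as the completion of $Q'_{j,q}$ at depth $n$, with independent delayed copies of $R_j[\Cone_n]$ at the inputs. This is a cone of depth $n+1$ with the same period.

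Fix $l\in\{0,\dots,N\}$ and consider the $l$-th test system of $\Cone_{n+1}$ at depth $n+1$. Define $m$ and $u$ in this system by \eqref{eq:mu}, with $W=W_{j,q}$. We must show that $|\widehat m|\geq\gamma$.

\textit{Conditional law.} Since $n>n_1$, Proposition \ref{prop:conditional} gives
\begin{equation}\label{eq:step1}
 |\widehat m-\widehat u|\,\leq\,2\eps\,.
\end{equation}

\textit{Effective field.} The quantity $\mu_W(\sigma_o|\sigma(t))$ is computed by the recursion \eqref{eq:recursion}, applied on both sides of the edge joining $o$ to the hub. The $i$-th relay would contribute the value $a^j_{\sigma_{o_i}(t)}$ if each pure cone contributed exactly its constant $x_\pm$. In fact each pure cone contributes the variable $X_d(t)$ of Lemma \ref{lem:cones}. By the Lipschitz property, replacing all these variables by $x_\pm$ changes the result by at most $N_{j,q}\,\eta_d\leq\eps$ in $L^1$. Replacing $Q'_{j,q}$ by $Q_{j,q}$ costs at most another $\eps$. Hence
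\begin{equation}\label{eq:step2}
 \big|\,u(t)-\E\tanh\big(X(t)+F(y_l)\big)\big|\,\leq\,2\eps\,,
\end{equation}
where $X(t)$ is the output of $Q_{j,q}$ with inputs $a^j_{\sigma_{o_i}(t)}$.

\textit{Marginal law.} Put $p(t)\equiv\cos(\omega t+\arg\widehat m_j)$. Apply Proposition \ref{prop:marginal} to each of the $B$ blocks. With probability at least $1-7B/(N\eps^2)\geq1-\eps$, all the block averages of the spins $\sigma_{o_i}(t)$ are within $2\eps$ of $\langle m_j\rangle+|\widehat m_j|\,p(t)$.

Recall that $|\widehat m_j|\geq\gamma$. On this event, if $p(t)\geq4\eps/\gamma$, all the block averages are at least $q+\eps$. Proposition \ref{prop:threshold} then gives $X(t)\geq x_0+\rho$. In the same way, $X(t)\leq x_0-\rho$ if $p(t)\leq-4\eps/\gamma$.

\textit{Conclusion.} Let $\bar u$ be the midpoint of the two numbers $\tanh(x_0\pm\rho+F(y_l))$. By \eqref{eq:gamma}, each of them is at distance at least $2\gamma$ from $\bar u$. The exceptional event contributes at most $2\eps$ to the expectation in \eqref{eq:step2}. Therefore
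\begin{equation}
 (u(t)-\bar u)\,p(t)\,\geq\,(2\gamma-4\eps)\,|p(t)|\qquad\text{whenever }|p(t)|\geq4\eps/\gamma\,.
\end{equation}
At the remaining times,
\[
 (u-\bar u)\,p\,\geq\,-2|p|\,\geq\,(2\gamma-4\eps)\,|p|-12\eps/\gamma\,.
\]
We average over a period, using $\langle p\rangle=0$ and $\langle|p|\rangle=2/\pi$. Together with \eqref{eq:step1} this gives
\begin{equation}
 |\widehat m|\,\geq\,\langle(u-\bar u)\,p\rangle-2\eps\,\geq\,\frac4\pi\,\gamma-6\eps-\frac{12\eps}\gamma\,\geq\,\Big(\frac4\pi-\frac{15}{100}\Big)\gamma\,>\,\gamma\,.
\end{equation}
Since $l$ was arbitrary, $(\mathrm I_{n+1})$ holds. This completes the proof of Theorem \ref{th:alternative}. \qed

\section{Appendix}

\subsection{Graphical construction: proof of Lemma \ref{lem:driven}}\label{subsec:graphical}

The rates \eqref{eq:generator} take values in an interval $[c_{\min},c_{\max}]\subset(0,\infty)$. Let $Z_v$ be a Poisson process of marks $(t,s,a)\in\R\times\{\pm1\}\times[0,c_{\max}]$ with unit intensity. At such a mark, the spin at $v$ is set equal to $s$ if
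\begin{equation}
 a\,\leq\,\varphi\Big(-2s\big(h+\beta\sum_{w\sim v}\sigma_w\big)\Big)\,,
\end{equation}
and is left unchanged otherwise. This produces the rates \eqref{eq:generator}. By (R2), each update preserves the order between configurations.

Call a unit time interval a \textit{reset} for a finite set $A$ if, during it, every vertex of $A$ receives exactly one mark, and that mark has $s=+1$ and $a\leq c_{\min}$. At the end of a reset all the spins in $A$ equal $+1$, whatever the past and the boundary condition. Disjoint unit intervals are resets independently, with a positive probability that does not depend on the signals.

Resets for $\Lambda$ occur arbitrarily far in the past, so they determine a unique process on the whole time axis. This is coupling from the past \cite{PW}. Covariance and periodicity follow from uniqueness. Part a) follows by starting from a reset for $A$ and using monotonicity. For part b), compare with the system whose signals always equal $b$. That system has law $\mu_\Lambda(\,\cdot\,|b)$, and the two agree at time $t$ if $[t-s,t]$ contains a reset.

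For part c), let $\nu_n(t)$ be the law at time $t$ of the $n$-th system. Pass to a subsequence along which $\nu_n(0)$ converges weakly to some $\nu$. Run the infinite dynamics from the configuration of the $n$-th system at time $0$, with the same noise. The two processes can disagree at $v$ at time $t$ only if some path from $\partial\Lambda_n$ to $v$ carries marks at increasing times in $[0,t]$. This has probability at most
\begin{equation}
 \sum_{i\,\geq\,\mathrm{dist}(v,\partial\Lambda_n)}\frac{\big(2c_{\max}(k+1)\,t\big)^i}{i!}\;,
\end{equation}
which tends to $0$ as $n\to\infty$. By the Feller property, $\nu_n(t)\to\nu P_t$ for every $t\geq0$. Hence $\nu P_\tau=\nu$. By dominated convergence, $\widehat m_n$ converges to the first harmonic of $t\mapsto\nu P_t(\sigma_o)$, which is therefore non-zero. \qed

\subsection{A covariance estimate}

\begin{lemma}\label{lem:cov}
Let $f_1,f_2$ be functions of finitely many of the i.i.d.\ variables $(Z_v)_{v\in\T}$, with $|f_i|\leq1$. Let $A_1,A_2\subset\T$ be disjoint. Suppose that, for $i=1,2$, there are $N^2$ automorphisms of $\T$ which leave $f_i$ invariant and map $\T\setminus A_i$ onto pairwise disjoint sets. Then $|\Cov(f_1,f_2)|\leq2/N$.
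\end{lemma}

\begin{proof}
Write the orthogonal Hoeffding decomposition $f_i=\sum_Uf_{i,U}$, indexed by the finite sets $U\subset\T$, where
\[
 f_{i,U}\,\equiv\,\sum_{V\subseteq U}(-1)^{|U\setminus V|}\,\E\big[f_i\,\big|\,(Z_v)_{v\in V}\big]\,.
\]
Define the weights
\begin{equation}
 w_i(v)\,\equiv\,\sum_{U\ni v}\frac{\|f_{i,U}\|_2^2}{|U|}\,,\qquad\text{so that}\qquad\sum_vw_i(v)=\Var f_i\leq1\,.
\end{equation}
An automorphism that leaves $f_i$ invariant also leaves $w_i$ invariant. The hypothesis therefore gives $\sum_{v\notin A_i}w_i(v)\leq N^{-2}$. By orthogonality and the Cauchy-Schwarz inequality,
\begin{equation}
 |\Cov(f_1,f_2)|\,\leq\,\sum_v\sum_{U\ni v}\frac{\|f_{1,U}\|_2\,\|f_{2,U}\|_2}{|U|}\,\leq\,\sum_v\sqrt{w_1(v)\,w_2(v)}\;.
\end{equation}
Split the last sum into the vertices outside $A_1$ and those in $A_1$. The latter are outside $A_2$. By the Cauchy-Schwarz inequality again, each part is at most $1/N$.
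\end{proof}

\end{document}
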